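\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\hgt}{ht}

\title{Counting elliptic curves with a point of order two by conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of elliptic curves over $\bQ$ of conductor at most $X$ with torsion subgroup $\bZ/2\bZ$ is asymptotic to a constant times $X^{3/4}$. We also prove that, in this ordering, almost all of these curves satisfy Szpiro's conjecture and their average rank is bounded. No conjecture is assumed, and no restriction is placed on the heights of the curves.
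\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Mazur \cite{mazur}, fifteen groups occur as torsion subgroups of elliptic curves over $\bQ$. Harron and Snowden \cite{HS} found the order of growth of the number of curves with each of these groups, when curves are ordered by na\"ive height. The height, however, measures an equation for the curve. The invariant that governs its $L$-function is the conductor, and one would like to count by conductor instead. This is a problem of a different nature. A bound on the height confines the coefficients to a box, whereas the assertion that a bound on the conductor confines them to a box of polynomial size is a form of the $abc$ conjecture. Even inside such a box, one must show that few curves have an unusually small conductor. We overcome both difficulties for $\bZ/2\bZ$, which is expected to be the most common non-trivial torsion subgroup.

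\subsection{The main result}

An elliptic curve over $\bQ$ with a marked point of order two has a unique equation
\[
E_{A,B}\colon y^2=x^3+Ax^2+Bx
\]
in which the point is $(0,0)$ and $(A,B)\in\bZ^2$ is \emph{minimal}, meaning that no prime $p$ has $p^2\mid A$ and $p^4\mid B$. For minimal $(A,B)\in\bZ_p^2$, let $f_p$ be the conductor exponent of $E_{A,B}$, and put
\[
i_p=p^{\val_p(B(A^2-4B))-f_p},\qquad \sigma_p=\int_{\text{minimal}} i_p^{3/4}\,dA\,dB.
\]
Let $\cE(X)$ be the set of isomorphism classes of elliptic curves $E/\bQ$ that have a rational point of order two and conductor $N_E\le X$.

\begin{theorem}\label{thm:main}
The number of elliptic curves $E/\bQ$ with $N_E\le X$ and $E(\bQ)_{\rm tors}\cong\bZ/2\bZ$ is asymptotic to $C_2X^{3/4}$, and so is $\#\cE(X)$, where
\[
C_2=\frac{(2+\sqrt2)\,\Gamma(1/4)^2}{3\sqrt\pi}\prod_p\sigma_p.
\]
For odd $p$, writing $x=p^{-1/4}$, we have
\[
\sigma_p=(1-x^4)(1+x^4+2x^5+3x^6+4x^7+4x^8+2x^9+x^{10}).
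\]
\end{theorem}

Watkins \cite[\S5]{watkins} discussed this family heuristically. Following work of Shankar, Shankar and Wang \cite{SSW} on general curves, Xiao \cite{xiao} counted two of its subfamilies by conductor. In one, $B(A^2-4B)$ is cubefree. In the other, the Szpiro ratios of $E$ and of its $2$-isogenous curve have mean below $155/68$. Barquero-Sanchez \cite{BS} recently counted the curves with $N_E\le X$ and height at most $X^{603/400}$. He removed the height restriction, for every torsion group, by assuming a moment estimate which Jeong, Oh and Park \cite{JOP} deduce from Vojta's truncated height inequality in all dimensions.

A proof of that inequality was announced in December 2026 and is still being examined; see \cite[\S1.6]{BS}. If confirmed, it will give Theorem~\ref{thm:main} with a power-saving error term, which we do not obtain. Our proof uses neither Vojta's inequality nor the $abc$ conjecture.

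\subsection{Refined results}

The proof shows that the na\"ive height $H(E)$ is rarely much larger than $N_E^{3/2}$. Szpiro's conjecture predicts $H(E)\ll N_E^{6+\epsilon}$, so it holds for almost all curves in $\cE(X)$.

\begin{theorem}\label{thm:szpiro}
For $T\ge1$, the number of $E\in\cE(X)$ with $H(E)>TN_E^{3/2}$ is
\[
\ll X^{3/4}\bigl(T^{-1/8}+1/\log X\bigr).
\]
\end{theorem}

The saving of $\log X$ is just enough to control ranks.

\begin{theorem}\label{thm:rank}
The average of $\rk E(\bQ)$ over $E\in\cE(X)$ is bounded as $X\to\infty$.
\end{theorem}

For the ordering by height this is due to Bhargava and Ho \cite{BH}, whose theorem we use. For the ordering by $|B(A^2-4B)|$ it is due to Xiao \cite{xiao}. The bounds by conductor in \cite{SSW} concern subfamilies with restrictions on the $j$-invariant and the discriminant.

\subsection{Overview of the proof}

\subsubsection{Triples}

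By a \emph{triple} we mean a solution in integers of
\[
a^2=b+c,\qquad a\ge0,\quad bc\ne0,
\]
such that $D=\gcd(b,c)$ divides $4\rad(D)^3$. Its \emph{conductor} is $N=\rad(b)\rad(c)$, and its \emph{defect} is $M=\max(|b|,|c|)^2/N\ge1$. A minimal pair gives the triple $(|A|,4B,A^2-4B)$. In \S\ref{s:reduction} we deduce the three theorems above from the following one.

\begin{theorem}\label{thm:triples}
Consider the triples with $N\le X$.
\begin{enumerate}
\item[(a)] For $1\le T\le X^{1/10}$, the number with $T\le M<2T$ is $\ll X^{3/4}T^{-1/5}$.
\item[(b)] The number with $M>X^{1/10}$ is $\ll X^{3/4}/\log X$.
\end{enumerate}
\end{theorem}

Part (a) is a lattice point count. For (b), suppose that $\rad(b)\le\rad(c)$, and consider $\zeta=(a+\sqrt b)/(a-\sqrt b)$. This number is close to $1$ at the primes dividing $b$, and its factorization mirrors that of $c$. As a result, $b$ and half of the factorization of $c$ determine the triple (\S\ref{s:tori}). At best, this leaves about $\rad(c)^{1/2}$ triples for each $b$, and $X^{3/4+o(1)}$ in all. It gives less when $c$ has large prime factors. We must do better in every case.

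\subsubsection{Polynomial height}

In \S\ref{s:poly} we treat $\max(|b|,|c|)\le X^\Lambda$, for any fixed $\Lambda$. We view triples as edges of a graph and multiply the numbers $\zeta^{\pm1}$ along walks, so that everything cancels except primes with one common exponent $e$. Extracting an $e$th root then lowers the height without weakening the congruence. The price is the $e$-torsion in the class group of $\bQ(\sqrt b)$. A combinatorial lemma shows that the known average bounds for this torsion always suffice.

\subsubsection{Large height}

In \S\ref{s:large} we treat $\max(|b|,|c|)>X^\Lambda$, with a power saving. Here we can only afford to know exponents approximately. We replace root extraction by an auxiliary polynomial, which applies to numbers that are only nearly perfect powers.

\subsection{Future directions}

It would be desirable to save a power of $X$ in Theorem~\ref{thm:triples}(b) by these methods. A basic obstruction is the case where $\rad(b)$ and $\rad(c)$ are each a product of two primes near $X^{1/4}$. We also do not treat torsion of odd order. The group $\bZ/3\bZ$ leads to $a^3=b+c$, where the expected exponent is $2/3$, and this seems to need a new idea.

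\subsection{Notation}

Throughout, $X$ is large in terms of all fixed parameters. We write $\rad(n)$ for the product of the primes dividing $n$. Besides the divisor bound, we use the following standard facts about non-zero integers of size $X^{O(1)}$. Only $X^{o(1)}$ such integers are composed of the primes dividing a given one. An equation $n_1x^2+n_2y^2=n_3$ with such coefficients has $X^{o(1)}$ solutions of size $X^{O(1)}$ \cite[Lemma~3.5]{VW}.

\section{From triples to elliptic curves}\label{s:reduction}

\subsection{Triples of small defect}

We prove Theorem~\ref{thm:triples}(a). Put $Y=(2TX)^{1/2}$, so that $|b|,|c|\le Y$. Fix $m_b=|b|/\rad(b)$ and $m_c=|c|/\rad(c)$. Since
\[
M=m_bm_c\max(|b|,|c|)/\min(|b|,|c|),
\]
we have $m_bm_c<2T$ and $\min(|b|,|c|)\le Ym_bm_c/T$.

The integers $b^*=m_b\rad(m_b)$ and $c^*=m_c\rad(m_c)$ divide $b$ and $c$, and their gcd $D^*$ divides $D$ and $a^2$. The least positive integer whose square is divisible by $D^*$ lies between $D^*/(2\rad D^*)$ and $m_b$. There are thus $\ll Y^{1/2}\rad(D^*)/D^*$ choices for $a$. Given $a$, the smaller of $b,c$ lies in one class modulo $b^*c^*/D^*$, and this modulus is at most $4T^2\ll Y/T$. We get $\ll Y^{3/2}/(T\rad(m_bm_c))$ triples. The series $\sum (m_bm_c)^{-\epsilon}/\rad(m_bm_c)$ converges for each $\epsilon>0$, so the total is $\ll X^{3/4}T^{-1/4+\epsilon}$. \qed

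\subsection{Deduction of the main results}

Assume Theorem~\ref{thm:triples}. At an odd prime $p$, the equation $E_{A,B}$ is minimal and $E[2]$ is tamely ramified. Hence $f_p$ is the number of the two integers $B$ and $A^2-4B$ that $p$ divides. The associated triple therefore has $N\le4N_E\ll N$, and each triple comes from at most two pairs. Since $H(E)\ll\max(|b|,|c|)^3=(MN)^{3/2}$, Theorem~\ref{thm:szpiro} follows.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $N_E=|B(A^2-4B)|/\prod_p i_p$. The substitution $w=8B-A^2$ shows that the region $|B(A^2-4B)|\le Y$ has area
\[
4Y^{3/4}\int_0^\infty\Bigl(\sqrt{t^4+1}-\sqrt{\max(t^4-1,0)}\Bigr)dt=\frac{(2+\sqrt2)\Gamma(1/4)^2}{3\sqrt\pi}\,Y^{3/4}.
\]
Fix $T\ge2$. Consider the minimal pairs with $N_E\le X$ such that $A^2,|B|\le TX^{1/2}$, such that $\val_p(B(A^2-4B))\le T$ for $p\le T$, and such that $i_p=1$ for $p>T$. For $p\le T$, the condition and the value of $i_p$ depend only on a congruence class to a fixed modulus. For $p>T$, the condition is that $p^2$ divides neither $B$ nor $A^2-4B$, and it fails for $O_T(X^{3/4}/p^2)$ non-singular pairs in the box. The usual squarefree sieve therefore counts these pairs as $(C(T)+o(1))X^{3/4}$, where $C(T)\to C_2$ by monotone convergence. The defect of the omitted pairs tends to infinity with $T$. By Theorem~\ref{thm:triples}, $C_2$ is finite and the number of all minimal pairs with $N_E\le X$ is asymptotic to $C_2X^{3/4}$.

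A curve of bounded defect has $H(E)\ll X^{3/2}$. By \cite{HS}, only $O(X^{1/2})$ curves of this height have torsion subgroup strictly containing $\bZ/2\bZ$. So curves with larger torsion contribute $o(X^{3/4})$ in all. Each of the other curves comes from exactly one pair.

Finally, let $p$ be odd. Good and multiplicative reduction contribute $(1-x^4)^2$ and $2(1-x^4)^2x^4/(1-x)$ to $\sigma_p$. Their twists $(pA,p^2B)$ contribute $(1-x^4)^2x^6$ and $2(1-x^4)^2x^7/(1-x)$. The pairs with $p\mid A$ and $\val_p(B)=1$ contribute $(1-x^4)x^8$, as do their twists. The sum is as stated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Descent by $2$-isogeny bounds the rank by a constant times the number of primes dividing $2N_E$, which is $\ll\log X/\log\log X$. The curves with $M>X^{1/10}$ thus contribute $o(X^{3/4})$ to the sum of the ranks.

Bhargava and Ho \cite{BH} prove that the $3$-Selmer group of $E_{A,B}$ has average size $4$ in the ordering by $\max(A^2,|B|)$. So the sum of $3^{\rk E}$ over the curves in $\cE(X)$ with $T\le M<2T$ is $\ll(TX)^{3/4}$. Apply the inequality $r\le k+k3^{r-k}$ with $k=1+\log T$. For $T\le X^{1/10}$, the ranks of these curves have sum $\ll(1+\log T)X^{3/4}T^{-1/5}$. Now sum over powers of two.
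\end{proof}

\section{Triples and tori}\label{s:tori}

From now on all triples have $N\le X$. By symmetry, we count only those with $\rad(b)\le\rad(c)$, so that $\rad(b)\le X^{1/2}$. Let $d$ be the squarefree integer for which $b/d$ is a square, and put
\[
g=\rad(D),\qquad H=\max(|b|,|c|)/D,\qquad Z=\prod_{p\mid c,\ p\nmid 2b}p.
\]
Thus $N\asymp\rad(b)gZ$. For $p\mid Z$, we call $e_p=\val_p(c)$ the \emph{exponent} of $p$. The \emph{special places} are $\infty$ and the primes dividing $2D$.

Let $K=\bQ(\sqrt d)$. Let $\bT$ be the group of elements of $K$ of norm one, or $\bQ^\times$ if $d=1$. Extend each absolute value $|\cdot|_v$ of $\bQ$ to $K$, and for $\alpha\in\bT$ put $\phi(\alpha)=(\log|\alpha|_v)_v$. The $\ell^1$-norm $\|\phi(\alpha)\|$ is twice the logarithmic Weil height $\hgt\alpha$. The finite part of $\phi(\alpha)$ lies in $\bL=\bigoplus\bZ\log p$, where the sum is over the split primes (all primes if $d=1$). The kernel of $\bT\to\bL$ consists of units. Its cokernel is a quotient of the class group of $K$, by the map $\mathfrak a\mapsto\mathfrak a/\bar{\mathfrak a}$.

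A \emph{modulus} is a vector $\lambda=(\lambda_v)$ of non-negative reals, supported on $\infty$ and the primes dividing some positive integer at most $X$. Put $|\lambda|=\sum\lambda_v$. We write $\alpha\equiv1\pmod\lambda$ if $|\alpha-1|_v\le\exp(-\lambda_v/2)$ for each finite $v$ in the support and if, when $\lambda_\infty>0$, we have $|\alpha|_\infty\asymp1$ and $|\alpha-1|_\infty\ll\exp(-\lambda_\infty/2)$. This is preserved by products and quotients of boundedly many elements.

To a triple we attach $\zeta=(a+\sqrt b)/(a-\sqrt b)\in\bT$. The identity $(\zeta-1)^2/\zeta=4b/c$ gives the following facts.
\begin{itemize}
\item The triple is determined by $d$, $D$ and $\zeta$.
\item The vector $\phi(\zeta)$ has norm $\log H+O(1)$. Its entry at $p\mid Z$ is $\pm e_p\log p$, and its other non-zero entries are at special places.
\item We have $\zeta\equiv1$ modulo $(\log^+|c/b|_v)_v$. We call this the \emph{modulus of the triple}. Its entries have sum $\log H$.
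\end{itemize}

\begin{lemma}\label{liouville}
If $\alpha\equiv1\pmod\lambda$ and $\alpha\ne1$, then $\|\phi(\alpha)\|\ge|\lambda|-O(1)$.
\end{lemma}

\begin{proof}
When $d\ne1$, the conjugate $\alpha^{-1}$ satisfies the same congruence. Hence $|\lambda|/2-O(1)\le\hgt((\alpha-1)^{-1})\le\hgt\alpha+\log2$.
\end{proof}

Let $t_e(d)$ be the order of the $e$-torsion subgroup of the class group of $K$.

\begin{lemma}\label{roots}
Fix $e\ge1$, and let $1\le Y\le X^{O(1)}$. Let $S\subset\bT$ consist of elements $\equiv1\pmod\lambda$. Suppose that for all $\alpha,\alpha'\in S$, the vector $\phi(\alpha/\alpha')$ has finite part in $e\bL$ and norm at most $2e\log Y$. Then
\[
\#S\le X^{o(1)}t_e(d)\bigl(1+Y\exp(-|\lambda|/2)\bigr).
\]
\end{lemma}

\begin{proof}
By our description of the kernel and cokernel, $\bT^e$ has index $\ll t_e(d)$ in the preimage of $e\bL$. Restrict to one coset and write $\alpha=\alpha_0\beta^e$, with $\alpha_0\in S$ fixed. At each $v$ in the support of $\lambda$, the number $\beta$ is within $O(\exp(-\lambda_v/2))$ of an $e$th root of unity in $\overline K_v$. The constant is $1$ unless $v\mid e\infty$. Fix these roots, in one of $X^{o(1)}$ ways.

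Let $\epsilon>0$, and choose a prime $\ell\asymp X^\epsilon(1+Y\exp(-|\lambda|/2))$ outside the support and not dividing $2d$. Fix $|\beta|_\ell$, in one of $O(\log X)$ ways. The ratios $\beta/\beta'$ then reduce modulo $\ell$ into a group of order at most $\ell+1$. So the $\beta$ fall into at most $\ell+1$ classes, within which $\beta/\beta'\equiv1\pmod\ell$. For distinct members of a class, the proof of Lemma~\ref{liouville} gives $2\log Y\ge|\lambda|+2\log\ell-O(1)$, which is false.
\end{proof}

\section{Triples of polynomial height}\label{s:poly}

In this section we prove the following part of Theorem~\ref{thm:triples}(b).

\begin{proposition}\label{poly}
Fix $\Lambda\ge1$. The number of triples with $M>X^{1/10}$ and $\max(|b|,|c|)\le X^\Lambda$ is $\ll X^{3/4}/\log X$.
\end{proposition}

A set of triples is \emph{negligible} if it has $O(X^{3/4-\epsilon})$ elements for some fixed $\epsilon>0$. When we fix an entry of $\phi(\zeta)$ or of a modulus at $\infty$, we mean up to $O(1)$. Given $b$ and $D$, we can fix the modulus of the triple, and $\phi(\zeta)$ at the special places, in $X^{o(1)}$ ways.

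Put $\kappa_e=0$ for $e\le4$ and $\kappa_e=\frac12-\frac1{2e}$ for $e\ge5$. Then
\begin{equation}\label{torsion}
\sum_{|d|\le Y}t_e(d)\ll_{e,\epsilon} Y^{1+\kappa_e+\epsilon}.
\end{equation}
This follows from genus theory for $e=2,4$, from Davenport--Heilbronn \cite{DH} for $e=3$, and from Ellenberg--Pierce--Wood \cite[Thm.~1.1]{EPW} for $e\ge5$.

\subsection{Preliminary reductions}

For a set $I$ of primes dividing $Z$, define its \emph{size} and \emph{mass} by
\[
s(I)=\sum_{p\in I}\frac{\log p}{\log Z},\qquad m(I)=\sum_{p\in I}\frac{e_p\log p}{\log Z}.
\]
Put $h=\log H/\log Z$, and let $m_0\ge0$ be $h$ minus the mass of all the primes dividing $Z$. The \emph{class} of exponent $e$ is the set of $p\mid Z$ with $e_p=e$. We claim that, apart from a negligible set,
\begin{equation}\label{reduced}
Z\ge X^{1/5},\qquad 1.01\le h\le5\Lambda,\qquad s(\text{class of exponent }2)\le3/4.
\end{equation}
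Write $r=\rad(b)$. A triple is determined by $r$ and $Z$ up to $X^{o(1)}$ choices, which disposes of $Z<X^{1/5}$. If the last condition fails, then $c=ux^2$, where $u$ has at most $(X/r)^{1/4}X^{o(1)}$ values for each $b$. The equation $a^2-ux^2=b$ then leaves $X^{5/8+o(1)}$ triples.

Suppose that $h<1.01$. As $D\le4g^3$ and $r\ll gZ$, we have $M\ll X^{0.02}g^5Z/r\ll X^{0.02}(g^3Z/r)^2$. Hence
\[
r^4Z^2=(rgZ)^3\cdot r/(g^3Z)\ll X^{2.96},
\]
and $H^{1/2}\ll X^{0.745}/r$. Lemma~\ref{roots}, with $e=1$ and $Y\asymp H$, leaves $X^{0.745+o(1)}/r$ triples for each $b$. This proves the claim, and we assume \eqref{reduced} for the rest of the section.

\subsection{Splitting the primes}

\begin{lemma}\label{split}
There is $\delta\in(0,1/(5\Lambda))$, depending only on $\Lambda$, such that each triple satisfies one of the following.
\begin{enumerate}
\item[(i)] Some set $I$ has $s(I)+\max(0,h/2-m(I)-m_0)\le1/2-\delta$.
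\item[(ii)] Some class $V$, of exponent at most $1/\delta$, has $s(V)\le1/2$ and $m(V)\ge h/2+\delta$.
\item[(iii)] The primes dividing $Z$ can be partitioned into $V,P,W$, where $s(W)\le s(V)\le1/2$, $s(P)\ge\delta$, and $P$ lies in a class of exponent $e\le1/\delta$, in such a way that
\[
s(W)+\kappa_e+\delta\le j\,s(P)\le h/2-s(W)-\kappa_e-\delta
\]
for some integer $j\ge1$. Moreover, either $j=1$ or $P$ is a single prime.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise, take a sequence of triples failing all three conditions with $\delta\to0$, and take limits along a non-principal ultrafilter. All quantities below are limits, unless we say ``termwise''. As $h$ is bounded, the sizes of the classes have sum $1$. Call a set \emph{dust} if its largest prime has size $0$. To obtain (iii), it suffices to have $s(W)\le s(V)\le1/2$ termwise and
\begin{equation}\label{window}
s(W)+\kappa_e<j\,s(P)<h/2-s(W)-\kappa_e.
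\end{equation}
Put $\mu(I)=m(I)-s(I)$ and $\mu=h-1>0$, so that $\mu=\mu(I)+\mu(I^c)+m_0$. The failure of (i) gives
\begin{equation}\label{excess}
\mu(I)+m_0\le\mu/2\qquad\text{whenever }s(I)<1/2.
\end{equation}
By continuity, this extends to sets of size $1/2$ that contain dust of positive size.

Suppose first that some class $P$, of exponent $e$ and size $s$, has size at least $1/2$ termwise. Take $W=\emptyset$ and $j=1$. We have $h\ge1+(e-1)s$. This gives \eqref{window} for $e\ge3$ because $\kappa_e<1/2$, and for $e=2$ because $s\le3/4$. If $e=1$, then \eqref{excess} applied to $P^c$ rules out $s>1/2$, and \eqref{window} holds again.

So every class has size less than $1/2$ termwise. By \eqref{excess} and the failure of (ii), every class $P$ has $\mu(P)\le\mu/2$. Let $e$ be the largest integer such that the primes of exponent at least $e$ have size at least $1/2$. Then $e\ge2$. Let $P$ be the class of exponent $e$, and let $U$ be the set of primes of larger exponent. Their sizes $s$ and $u$ satisfy
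\begin{equation}\label{median}
u<1/2\le u+s,\qquad (e-1)s\le\mu/2,\qquad eu\le\mu(U)+m_0\le\mu/2.
\end{equation}

We need one more observation. Partition the primes into $B_1,B_2,J$, with $s(B_i)<1/2$. Suppose that the exponents $e'$ in $J$ are bounded and satisfy $h>2+4\kappa_{e'}$. \emph{Then $J$ is dust.} Indeed, suppose that its largest prime $p$ has size $s'>0$. Add the other primes of $J$ to $B_1$ one at a time, stopping before the size exceeds $1/2$, and add the rest to $B_2$. Both resulting sets have size at most $1/2$ termwise, and the smaller has size at most $(1-s')/2$. The interval in \eqref{window} then has length greater than $s'$, so (iii) holds with the single prime $p$.

\emph{Case 1: $h\le2$.} If $e\ge3$, then \eqref{median} gives $s+u\le1/4+1/6$, which is impossible. So $e=2$ and $\mu=s+\mu(U)+m_0$. This forces $s=\mu/2$ and $u\le s/2$. Take $V$ and $W$ to be $U$ and the class of exponent $1$, in the appropriate order. Then \eqref{window} holds with $j=1$.

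\emph{Case 2: $h>2$, and either $e\le4$ or $h\ge4$.} The observation, with $B_1=U$ and $B_2=\emptyset$, shows that $P$ is dust. Complete $U$ to a set $I$ of size $1/2$ using primes of $P$. By \eqref{excess},
\[
\tfrac12(e-1)+u\le\mu(I)\le\mu(I^c)\le\tfrac12(e-1)-(1-u-s).
\]
This gives $s=1$, a contradiction.

\emph{Case 3: $2<h<4$ and $e\ge5$.} By \eqref{median}, either $e=5$, $s<3/8$ and $u<3/10$, or else $e=6$ and $1/4<s<3/10$. Let $B_1=P$, and let $B_2$ consist of the other primes of exponent at least $5$. Since $\mu<3$, we have $s(B_1\cup B_2)<3/4$. So $s(B_2)<1/2$ in both cases, and then $s(B_2)<3/8$ by \eqref{excess}. Thus both $B_i$ have size less than $3/8$, and one has size less than $3/10$. The remaining set $J$ has $3/10<s(J)\le1/2$, and it is dust by the observation.

Divide $J$ so as to complete $B_1$ and $B_2$ to sets of size $1/2$. By \eqref{excess}, each of these sets $I$ has $\mu(I)=\mu/2$, however the division is made. Hence $J$ is a single class, up to a set of size $0$ which we add to $B_1$. Now \eqref{window} holds with $j=1$ and this class in the role of $P$.
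\end{proof}

\subsection{Counting triples in a family}

Suppose that the primes dividing $Z$ have been partitioned into $V,P,W$. We write $v$ for the restriction of $\phi(\zeta)$ to $V$, and $w$ for its restriction to $W$ and the special places. Both vectors are extended by zero.

\begin{lemma}\label{pairs}
Let $\cF$ be a set of triples with the same $d$ and $D$, with $\zeta\equiv1\pmod\lambda$, each equipped with such a partition. Suppose that the primes in $P$ always have exponent $e$ and product at most $Y$. If $b,v,w$ take $n_b,n_v,n_w$ values, then
\[
\#\cF\ll n_v+X^{o(1)}n_bn_w\Bigl(n_vt_e(d)\bigl(1+Y^2\exp(-|\lambda|/2)\bigr)\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
There are at least $(\#\cF)^2/n_v-\#\cF$ ordered pairs of distinct triples with the same $v$. Fix their values $b_1,b_2,w_1,w_2$. By Lemma~\ref{roots}, the ratio $\zeta_1/\zeta_2$ takes at most $X^{o(1)}t_e(d)(1+Y^2\exp(-|\lambda|/2))$ values. Fix it too. Every prime occurring in $\xi=c_1/c_2$ is special or lies in the support of $w_1$, $w_2$ or $\phi(\zeta_1/\zeta_2)$. So $\xi$ takes $X^{o(1)}$ values. Finally $a_1^2-\xi a_2^2=b_1-\xi b_2$, and the right side is non-zero because the triples are distinct. This leaves $X^{o(1)}$ pairs.
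\end{proof}

Let $\theta>0$ be small in terms of $\Lambda$ and $\delta$. The constants in $O(\theta)$ and $O(\sqrt\theta)$ will depend only on $\Lambda$. A \emph{family} is a set of triples with the same $d$ and $D$, with $R\le\rad(b)<2R$ for some $R$, and with a common divisor $b_0$ of the $b$'s such that $|b/b_0|\le X^\theta$. Put $\tau(d)=\sum_{e\le1/\delta}t_e(d)|d|^{-\kappa_e}\ge1$.

\begin{proposition}\label{family}
There is $\delta_1>0$ such that every family $\cF$ satisfies
\begin{equation}\label{familybound}
\#\cF\ll\frac{(X/gR)^{1/2}}{\log X}+X^{-\delta_1}\tau(d)(X/R)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{split} to each triple. In cases (ii) and (iii), remove from $V$ primes of size less than $\theta$, until none remain or their total size reaches $\theta$. In case (iii), put them in $W$. We lose size at most $2\theta$, and in case (ii) mass $O(\theta)$. Afterwards either $s(V)\le1/2-\theta$, or all primes in $V$ are at least $X^{\theta/5}$. In the latter case their number and exponents are bounded. Since $Z\le X/gR$, an upper bound sieve gives
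\[
n_v\ll(X/gR)^{1/2}/\log X.
\]

Divide $\cF$ into $O(1)$ pieces, on which the case and the integers $e,j$ are constant. We also require that $\log Z/\log X$, $\log^+|c/b|/\log X$, $h$, and the sizes and masses of the chosen sets vary by at most $\theta$. We work on one piece, and treat these quantities as constants, with errors $O(\theta)$. Since $Z\ge X^{1/5}$ and $Z,|d|\ll X/R$, it suffices to prove
\begin{equation}\label{goal}
\#\cF\ll n_v+Z^{1/2-\delta_2}\bigl(1+t_e(d)Z^{-\kappa_e}\bigr)
\end{equation}
for some fixed $\delta_2>0$. Let $\lambda_p=\max(0,\val_p(b_0/D))\log p$, and let $\lambda_\infty$ be the least value of $\log^+|c/b|$. Then every $\zeta$ is $\equiv1\pmod\lambda$, and $|\lambda|\ge(h-O(\theta))\log Z$.

In case (i), fix $\phi(\zeta)$ on $I$ and the special places, in one of $Z^{s(I)+O(\theta)}$ ways. Lemma~\ref{roots}, with $e=1$ and $Y=Z^{h-m(I)-m_0+O(\theta)}$, gives $\#\cF\le Z^{1/2-\delta+O(\theta)}$. In case (ii), Lemma~\ref{liouville} applied to $\zeta/\zeta'$ shows that $v$ determines the triple.

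In case (iii), write $s=s(P)$. We have $n_v\le Z^{s(V)+O(\theta)}$ and $n_w\le Z^{s(W)+O(\theta)}$, and
\begin{equation}\label{gain}
s(W)+\kappa_e+\max(0,2js-h/2)\le js-\delta+O(\theta).
\end{equation}
If $j=1$, Lemma~\ref{pairs} gives \eqref{goal}.

Suppose then that $P=\{p\}$. The \emph{label} of a triple is $p$ together with the sign of $\log|\zeta|_p$. If $m(V)\ge h/2+\sqrt\theta$, we argue as in case (ii). If $m(W)+m_0\ge h/2-\sqrt\theta$, we argue as in case (i) with $I=W$, noting that $s(W)\le(1-\delta)/2+2\theta$. Otherwise, the same two arguments show that $v$ and the label determine the triple, and that $w$ and the label leave $Z^{O(\sqrt\theta)}$ triples.

Form the bipartite multigraph in which each triple is an edge from its $v$ to its $w$. By repeatedly deleting vertices of small degree, we find a non-empty subgraph with degrees at least $\#\cF/(3n_v)$ on one side and $\#\cF/(3n_w)$ on the other. We may assume that the first exceeds $8j$ and the second exceeds $Z^{\delta/4}$, since otherwise \eqref{goal} holds. From a fixed vertex $w_0$, take walks of length $2j$ whose labels have distinct primes. These realize
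\[
\gg\bigl((\#\cF)^2/n_vn_w\bigr)^jZ^{-O(\sqrt\theta)}
\]
sequences of labels.

To a walk attach $\alpha=\zeta_1\zeta_2^{-1}\cdots\zeta_{2j}^{-1}$. The intermediate vertices cancel. So if the walk ends at $w'$, then $\phi(\alpha)=w_0-w'+e\psi$ up to $O(1)$ at $\infty$, where $\psi\in\bL$ has entries $\pm\log p$ at the $2j$ labels. Given $w'$, the element $\alpha$ thus determines the sequence of labels up to $O(1)$ choices. Lemma~\ref{roots}, with $Y=Z^{2js+O(\theta)}$, bounds the number of $\alpha$. We obtain
\[
(\#\cF)^{2j}\ll Z^{O(\sqrt\theta)}(n_vn_w)^jn_w\,t_e(d)\bigl(1+Z^{2js-h/2}\bigr)\ll Z^{j-\delta+O(\sqrt\theta)}t_e(d)Z^{-\kappa_e}
\]
by \eqref{gain}. As $j\le5\Lambda/\delta$, this proves \eqref{goal}.
\end{proof}

\subsection{Summing over families}

There are too many $b$ of bounded radical for us to use one family for each. We therefore merge those that differ at small primes. Let $k$ be an integer that is large in terms of $\Lambda$ and $\theta$, and let $\eta=\theta/(2k)$.

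List the primes dividing $b$ in increasing order, and let $r_0$ be the largest initial product that is at most $X^\eta$. Obtain $b_0$ from $b$ by lowering each exponent, by the least even amount necessary, to at most $1$ for $p\mid r_0$ and to at most $k$ for $p\nmid r_0$. Then $b/b_0$ is a square, and each $b_0$ comes from at most $X^{\eta+o(1)}$ integers $b$. Let $R$ be the power of two with $R\le\rad(b)<2R$.

\begin{lemma}\label{keys}
The sum of the right side of \eqref{familybound} over the values of $(D,R,b_0)$ is $\ll X^{3/4}/\log X$.
\end{lemma}

\begin{proof}
Given $d$ and $R$, there are at most $X^{o(1)}R/|d|$ pairs $(D,b)$. By \eqref{torsion}, $\sum\tau(d)/|d|\le X^{o(1)}$. So the second term has sum at most $X^{3/4-\delta_1+o(1)}$, even if we sum over all $(D,b)$.

Given $D$ and $R$, there are at most $X^{o(1)}R/g$ integers $b$. This suffices for the first term if $g>X^{\eta/8}$ or $R\le X^\eta$. Otherwise, we claim that there are $\ll(k+1)^{\omega(g)}R/g$ values of $b_0$, where $\omega$ counts prime factors. The lemma follows, since $\sum_D(k+1)^{\omega(g)}g^{-3/2}$ converges.

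Let $r'\le2R/g$ be the product of the primes dividing $b_0$ but not $g$. The $b_0$ with $r'\le RX^{-\eta/8}/g$ number $\ll R/g$. For the others, $\rad(b)/r'\le2X^{\eta/4}$. Let $p_*$ be the least prime dividing $b$ but not $r_0$, and define $i\ge1$ by $X^{1/(i+1)}<p_*\le X^{1/i}$. As $r_0p_*>X^\eta$, the primes up to $X^{1/i}$ that divide $r'$ have product exceeding $X^{\eta/2}$. For any constant $C$, Rankin's method with $t=Ci/\log X$ bounds the number of such $r'$ by
\[
\frac{2R}gX^{-t\eta/2}\prod_{p\le X^{1/i}}\Bigl(1+\frac{p^t-1}p\Bigr)\ll_C\frac Rg\exp(-C\eta i/2).
\]
The integer $b_0$ is squarefree at primes below $p_*$, and it has at most $i$ prime factors above $X^{1/(i+1)}$. So each $(r',i)$ gives at most $2(k+1)^{\omega(g)}k^i$ values of $b_0$. The sum over $i$ converges when $C$ is large.
\end{proof}

This accounts for the triples with $b/b_0\le X^\theta$. Moreover, Proposition~\ref{family}, applied to families with $b$ constant, shows that the triples with $g>X^\eta$ or $\rad(b)<X^{1/2-\eta}$ are negligible.

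\subsection{The remaining triples}

We may now assume that
\[
b/b_0>X^\theta,\qquad g\le X^\eta,\qquad \rad(b)\ge X^{1/2-\eta},\qquad\rad(c)\le X^{1/2+\eta}.
\]
The primes with $\val_p(b)\le k$ contribute at most $r_0^k\le X^{\theta/2}$ to $b/b_0$. Hence $b$ has a divisor $q\in[X^{\theta/4},X^{\theta/2}]$ with $\rad(q)\le X^{\Lambda/k}$.

\begin{lemma}
The remaining triples for which some subset of a class has product $x\in[X^\theta,X^{1/4-\theta}]$ are negligible.
\end{lemma}

\begin{proof}
Fix $q$, the exponent $e\le\Lambda/\theta$ of the class, and a range $Y\le x<2Y$. Sort the triples by $b$, $x$ and $a\bmod x^e$. As $a^2\equiv b\pmod{x^e}$, there are at most $X^{1/2+o(1)}Y$ groups. For distinct triples in a group, write $c_i=u_ix^e$, $a_1-a_2=yx^e$ and $a_1+a_2=z$. Then $yz=u_1-u_2\ne0$, so there are at most $X^{1+2\eta+o(1)}Y^{-2}$ choices for $(u_1,u_2,y,z)$. Moreover,
\[
4b=y^2x^{2e}-2(u_1+u_2)x^e+z^2.
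\]
The content of this polynomial in $x$ divides both $4b$ and $(yx^e+z)^2=4a_1^2$, so it is $\ll X^{3\eta}$. By Konyagin \cite{konyagin}, a primitive polynomial of degree $n$ has $O_n(Q^{1-1/n})$ roots modulo any $Q$. Hence $q\mid b$ holds for $\ll YX^{-\theta^2/(10\Lambda)}$ values of $x$. By Cauchy--Schwarz, the number of triples is at most
\[
X^{3/4-\theta+o(1)}+X^{3/4+\eta-\theta^2/(20\Lambda)+o(1)}.
\]
There are at most $X^{\Lambda/k+o(1)}$ choices for $q$, and $k$ is large.
\end{proof}

For the triples that are left, the primes up to $X^{1/4-\theta}$ in any one class have product less than $X^\theta$. The primes of exponent above $\theta^{-1/2}$ have product at most $X^{\Lambda\sqrt\theta}$. Thus $Z$ is an integer of size $X^{O(\sqrt\theta)}$ times one or two primes exceeding $X^{1/4-\theta}$. These primes have exponent at most $5\Lambda$.

Suppose that there is one such prime $p$, of exponent $e$. For each $b$, fix $\phi(\zeta)$ away from $p$, in one of $X^{O(\sqrt\theta)}$ ways. Lemma~\ref{roots} leaves $X^{o(1)}t_e(d)(1+pH^{-1/2})$ triples. Up to $X^{o(1)}$, this is at most $Z^{0.495}$ if $e=1$, and at most $\tau(d)X^{\kappa_e/2}$ if $e\ge2$. The sum over $b$ is negligible.

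Suppose that there are two. Each is at most $X^{1/4+2\theta}$, and $H\ge X^{0.504}$. Let $n$ be the product of the primes with $\val_p(b)=1$. If $n>X^{1/4+\theta}$, interchange the roles of $b$ and $c$ in \S\ref{s:tori}. Fix $c$ and $b/n$, and apply Lemma~\ref{roots} with $e=1$ and $Y\ll X^{1/2}/\rad(b/n)$. This gives at most $X^{1/2+\eta+o(1)}(X^{1/4-\theta}+X^{0.248})$ triples, which is negligible.

If $n\le X^{1/4+\theta}$, fix $(D,R,b_0)$ and the exponent $e$ of the larger prime. Apply Lemma~\ref{pairs}, with $P$ the larger prime and $V$ the smaller. Here $n_v\ll(X/gR)^{1/2}/\log X$ and $n_bn_w\le X^{O(\sqrt\theta)}$. Use the finite part of the modulus defined by $b_0$ above. It satisfies
\[
\exp|\lambda|\ge|b_0|/D\ge|d|\bigl(\rad(b)/nr_0\bigr)^2/D\gg|d|X^{1-7\eta}n^{-2}.
\]
Since $n\le|d|\le X^{1/2}$,
\[
t_e(d)\bigl(1+Y^2\exp(-|\lambda|/2)\bigr)\le X^{O(\theta)}\tau(d)\bigl(X^{\kappa_e/2}+n^{1/2+\kappa_e}\bigr)\le\tau(d)X^{1/4-1/(8e)+O(\theta)}.
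\]
So these triples also satisfy a bound of the form \eqref{familybound}. Lemma~\ref{keys} completes the proof of Proposition~\ref{poly}.

\section{Triples of large height}\label{s:large}

The following result finishes the proof of Theorem~\ref{thm:triples}(b).

\begin{proposition}\label{large}
There are constants $\Lambda,\gamma>0$ such that the number of triples with $\max(|b|,|c|)>X^\Lambda$ is at most $X^{3/4-\gamma/10+o(1)}$.
\end{proposition}

\subsection{Numbers that are nearly powers}

We first prove a bound for two logarithms of numbers close to $1$, at many places at once. The gain from closeness to $1$ goes back to Shorey \cite{shorey}, and Bugeaud \cite{bugeaud} treats several primes at once over $\bQ$.

\begin{lemma}\label{twologs}
There is an absolute constant $C$ with the following property. Let $\lambda\ne0$ be a modulus, and let $\alpha\equiv1\pmod\lambda$. Let $\beta\in\bT$ be of infinite order, with $|\beta|_\infty\asymp1$ and $\hgt\beta\le X$. Suppose that $|\beta-1|_v\le\exp(-W\lambda_v/|\lambda|)$ on the support of $\lambda$, where $W\ge C\log X$. Let $1\le f\le X^4$ be an integer, and put $\xi=\beta^f/\alpha$. Then
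\[
fW\le C(\hgt\xi+W)\qquad\text{or}\qquad|\lambda|W\le C\hgt\beta\,(\hgt\xi+W).
\]
\end{lemma}

\begin{proof}
Lemma~\ref{liouville} gives $\hgt\beta\gg W$. Put
\[
m=2\lceil50\hgt\xi/W\rceil+20,\qquad n=2\lceil50\hgt\beta/W\rceil,\qquad T=mn/2.
\]
If $m>f$, the first inequality holds, so assume $m\le f$. By Siegel's lemma, there is a non-zero $P=\sum_{j<n}P_j(z)y^j\in\bZ[z,y]$, with $\deg P_j<m$ and coefficients $X^{O(T)}$, such that $P(z,z^f)$ vanishes to order $T$ at $z=1$. Let $\partial=z\,\partial_z+fy\,\partial_y$.

We claim that $\Theta=(\partial^kP)(\beta^r,\xi^r)$ is non-zero for some $0\le k\le T/2$ and $1\le r\le5$. The non-zero functions among the $z^{jf}P_j(z)$ are linearly independent, since $m\le f$. Their Wronskian is a power of $z$ times a non-zero polynomial of degree less than $mn$. If the claim fails, then $\sum_j\alpha^{-rj}z^{jf}P_j(z)$ vanishes to order more than $T/2$ at $\beta^r$. The Wronskian then vanishes to order at least $T/2-n\ge mn/5$ at each of five distinct non-zero points. This is impossible.

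At each place of $K$ we have $|\Theta|\le\max(1,|\beta|)^{5m}\max(1,|\xi|)^{5n}$, with an additional factor $X^{O(T)}$ at the infinite places. Above a place $v$ in the support of $\lambda$ we can improve this. Replacing $\xi$ by $\beta^f=\alpha\xi$ changes $\Theta$ by a multiple of $\alpha-1$, and $(\partial^kP)(z,z^f)$ is divisible by $(z-1)^{T/2}$ in $\bZ[z]$. We thus gain the factor $\exp(-U\lambda_v/|\lambda|)$, where $U=\min(TW,|\lambda|)/2$. For $v=\infty$ this uses that the quotient by $(z-1)^{T/2}$ has degree less than $m+nf$ and coefficients $X^{O(T)}$, and that $|\beta^f|\asymp|\xi|$. The product formula gives
\[
U\le5m\hgt\beta+5n\hgt\xi+O(T\log X)\le TW/5+O(T\log X)<TW/2.
\]
Hence $|\lambda|<TW$, which gives the second inequality.
\end{proof}

A single triple does not supply a $\beta$ close to $1$. Many triples do, after we take products.

\begin{lemma}\label{nearpower}
For each $\epsilon\in(0,1)$ there is $\nu(\epsilon)\in(0,1/4)$ with the following property. Let $\lambda\ne0$ be a modulus, $\phi_0$ a vector, and $f$ an integer with $1/\nu(\epsilon)\le f\le X^4$. Let $\Psi\subset\bL$ consist of vectors that vanish on the support of $\lambda$ and satisfy $\|\psi\|\ll\log X$ and $f\|\psi\|\le|\lambda|/\epsilon$. Suppose that for each $\psi\in\Psi$ there is $\alpha_\psi\equiv1\pmod\lambda$ with
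\[
\|\phi(\alpha_\psi)-\phi_0-f\psi\|\le\nu(\epsilon)f\log X.
\]
Then $\#\Psi\le X^\epsilon$.
\end{lemma}

\begin{proof}
Suppose not. Each $\psi$ has $o(\log X)$ non-zero entries. Choosing a sign for each prime at random, we find $X^{\epsilon/2}$ members of $\Psi$ whose entries all have the chosen signs. Let $m$ be a large absolute multiple of $\lceil1/\epsilon\rceil$. By the divisor bound, the sums of $m$ of these members take at least $X^{\epsilon m/3}$ values.

The class number times one plus the regulator of $K$ is $O(X)$. So the sums fall into $O(X)$ sets, within which each difference is the finite part of $\phi(\beta)$ for some $\beta\in\bT$ with $|\beta|_\infty\asymp1$. (For $d=1$, sort by the integer part of the sum of the entries.) Take the largest set, and form these elements $\beta$ relative to one of its members. They are units at the primes in the support of $\lambda$.

Put $W=\epsilon m(\log X)/10$. Sort the elements modulo $p^{\lceil W\lambda_p/(|\lambda|\log p)\rceil}$ for each $p$, and into discs of radius a small multiple of $\exp(-W\lambda_\infty/|\lambda|)$. There are $O(X^2\exp(2W))$ possibilities, so two elements fall together. Their ratio $\beta$ satisfies the hypotheses of Lemma~\ref{twologs}.

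Let $\alpha$ be the corresponding ratio of two products of $m$ elements $\alpha_\psi$. The vector $\phi_0$ cancels. Writing $\nu=\nu(\epsilon)$, we have
\[
\hgt\beta\ll m|\lambda|/(\epsilon f),\qquad\hgt(\beta^f/\alpha)+W\ll m\nu f\log X,
\]
with absolute constants. Lemma~\ref{twologs} gives $\epsilon\ll\nu$ or $\epsilon^2\ll m\nu$. Both fail when $\nu$ is small.
\end{proof}

\subsection{Profiles}

The curve $y^2=x^3+2ax^2+bx$ has conductor $O(X^2)$ and $j$-invariant $64(b+4c)^3/(b^2c)$. Murty and Pasten \cite{MP} show that the Faltings height of any $E/\bQ$ is $O(N_E\log N_E)$. The same then holds for $\hgt j(E)$, and so $\log H\le X^3$.

Let $\nu=\nu(1/100)$, and let $\gamma$ be small in terms of $\nu$. Put
\[
\gamma'=\gamma/100,\qquad B_0=\lceil4/\nu\rceil^{\lceil1/\gamma'\rceil},\qquad\eta=\nu/(20B_0).
\]
Let $\rho$ be small in terms of all of these, and then let $\Lambda$ be large. Fix $r=\rad(b)$, $d$ and $D$, and put $Z_0=X/r\ge X^{1/2}$. It suffices to show that there are at most $Z_0^{1/2-\gamma/5}X^{o(1)}$ corresponding triples.

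We use approximation classes in the manner of Mahler and Evertse \cite{evertse}. Fix $L$ with $L\le\log H\le(1+\rho)L$, in one of $O(\log X)$ ways. Then $L\ge\frac12\Lambda\log X$. Consider vectors of norm $O(L)$ supported on a given set of $n=o(\log X)$ places. Rounding their entries down to multiples of $\rho L/n$ changes them by at most $\rho L$, and leaves $\exp(O(n))=X^{o(1)}$ possibilities. Applying this to the modulus of the triple, we may fix $\lambda$ with $|\lambda|\ge(1-\rho)L$ and $\zeta\equiv1\pmod\lambda$.

Let $I$ consist of special places and primes dividing $Z$. In this section its \emph{size} and \emph{mass} are
\[
s(I)=\sum_{p\in I,\ p\mid Z}\frac{\log p}{\log Z_0},\qquad m(I)=\sum_{v\in I}\frac{\bigl|\log|\zeta|_v\bigr|}L.
\]
The total size is at most $1$, and the total mass is $1+O(\rho)$. The \emph{profile} of the triple on $I$ is the set $I$ together with the rounded restriction of $\phi(\zeta)$ to $I$. There are at most $Z_0^sX^{o(1)}$ profiles on sets of size at most $s$. By Lemma~\ref{liouville},
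\begin{equation}\label{gap}
\text{knowing $\phi(\zeta)$ to within $O(\rho L)$ on a set of mass $\ge\tfrac12+\sqrt\rho$ determines $\zeta$.}
\end{equation}

\subsection{Proof of Proposition~\ref{large}}

Call a prime dividing $Z$ \emph{small} if its size is less than $\gamma'$, and \emph{large} otherwise. The signs below are those of $\phi(\zeta)$. There are three cases.

\emph{Case 1: every prime has size less than $\gamma$.} Order the primes by decreasing exponent. Let $I$ consist of the special places and the longest initial segment of size at most $1/2-\gamma$. If $m(I)\ge1/2+\gamma$, then \eqref{gap} leaves $Z_0^{1/2-\gamma}X^{o(1)}$ triples.

Otherwise there is a next prime, of exponent $f$, and $s(I)>1/2-2\gamma$. Put $t=f\log Z_0/L$. We have $m(I)\ge ts(I)$ and $m(I^c)\le ts(I^c)$, so $t=1+O(\gamma)$. For $\psi=(\pm\log p)_{p\mid Z}$,
\[
\|\phi(\zeta)-f\psi\|/L=m(I)-m(I^c)+t\bigl(s(I^c)-s(I)\bigr)\ll\gamma.
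\]
The bound persists if we replace $f$ by the fixed integer $\lfloor L/\log Z_0\rfloor$. By Lemma~\ref{nearpower}, there are at most $X^{1/100}$ values of $\psi$. Each determines the triple, by Lemma~\ref{liouville}.

\emph{Case 2: the small primes have total size at most $2/5$, or total mass at most $\eta$.} Fix the profile on the special places, together with the small primes if their size is at most $2/5$. Let $\phi_0$ be its vector. There are at most $1/\gamma'$ large primes. By Dirichlet's theorem, there are integers $1\le B\le B_0$ and $n_p\ge0$ with
\[
|Be_p(\log X)/L-n_p|\le\nu/4\qquad\text{for all large }p.
\]
Fix $B$, and put $f=\lfloor L/(B\log X)\rfloor$. The $n_p$ are bounded independently of $\Lambda$, so $|e_p-fn_p|\le\nu f/2$. Let $\psi$ have entries $\pm n_p\log p$ at the large primes. Then $f\|\psi\|\le2L$, and
\[
\|\phi(\zeta)-\phi_0-f\psi\|\le\tfrac12\nu f\log X+(\eta+\rho)L\le\nu f\log X\le\nu L.
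\]
As before, $\psi$ takes at most $X^{1/100}$ values and determines the triple. We get at most $Z_0^{2/5}X^{1/100+o(1)}$ triples.

\emph{Case 3: neither case applies.} Let $p$ be the largest prime, which has size at least $\gamma$. Dividing the small primes into blocks, we find a block of size at most $2\gamma'$ and mass at least $\gamma'\eta/2$. Let $J$ consist of this block and the special places.

Distribute the primes outside $J\cup\{p\}$ between two sets $V_1,V_2$, large primes first, always adding to the set of smaller size. Each large prime other than $p$ has size less than $3/10$, and the available small primes have total size more than $3/10$. So the final sizes differ by at most $\gamma'$, and $s(V_i)\le1/2-\gamma/3$.

If some $J\cup V_i$ has mass at least $1/2+\sqrt\rho$, then \eqref{gap} finishes the count. Otherwise $m(V_i)\le1/2-2\sqrt\rho$ for both $i$, and $m(\{p\})\ge\gamma'\eta/4$. Fix the profile on $J$. Also fix, in one of $O(1)$ ways, an integer $f$ with $|e_p-f|\le\rho L/\log X$. Then $f\log X\asymp L$, with constants independent of $\rho$ and $\Lambda$. We claim that at most $Z_0^{1/2-\gamma/4}$ triples remain. This suffices, since $J$ has size at most $\gamma/50$.

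Suppose that more remain. Regard each triple as an edge joining its profiles on $V_1$ and $V_2$, labelled by $p$ and its sign. By \eqref{gap}, an edge is determined by its label and either endpoint. This bipartite multigraph has at most $Z_0^{1/2-\gamma/3}X^{o(1)}$ vertices, so it has a subgraph of minimum degree at least $X^{\gamma/25}$.

Put $j=\lceil25/\gamma\rceil$. From a fixed vertex there are $\gg X^2$ walks of length $2j$ whose labels have distinct primes, and $\gg X$ of them have the same endpoint. For each of these, let $\alpha$ be the alternating product of the numbers $\zeta$. Let $\psi$ be the alternating sum of the vectors $\pm\log p$ given by the labels. Then $\alpha\equiv1\pmod\lambda$ and
\[
\|\phi(\alpha)-\phi_0-f\psi\|\ll j\rho L,
\]
where $\phi_0$ is the difference of the vectors of the two end profiles. Also $\|\psi\|\le2j\log X$, and $f\|\psi\|\le|\lambda|/\epsilon$ for some $\epsilon<1/2$ independent of $\rho$ and $\Lambda$. For $\rho$ small and $\Lambda$ large, Lemma~\ref{nearpower} allows at most $X^\epsilon$ values of $\psi$. But each $\psi$ comes from $O(1)$ walks. This contradiction proves the claim, and with it Proposition~\ref{large}. \qed

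\end{document}
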